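\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\Bs{\mathbf{B}}

\title[Rational maps of small degree]{Rational maps of small degree from very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $c>1$ with the following property. If $A$ is a very general complex abelian variety of dimension $n$, with a polarization of any type, then every generically finite dominant rational map from $A$ of degree less than $c^n$ is birationally a quotient by a finite group. In particular, the degree of irrationality of $A$ is at least $c^n$. The lower bounds in the literature are linear in $n$.
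\end{abstract}

\maketitle

\section{Introduction}

An abelian variety is rarely a Galois cover of projective space. Auffarth and Lucchini Arteche prove in \cite{ALA} that if $G$ fixes the origin of $A$ and $A/G\cong\PP^n$, then $A$ is a power of an elliptic curve, and that for $n\geq3$ there are only two families of such actions. On the birational side, Koll\'ar and Larsen decide in \cite{KL} when $A/G$ is uniruled. These results say nothing about the maps that do not come from a group. Every abelian variety has dominant rational maps to $\PP^n$, and the least degree of such a map is its \emph{degree of irrationality} $\irr(A)$.

For abelian surfaces this invariant was studied by Yoshihara \cite{Yos}. After work of Chen \cite{Chen}, Chen and Stapleton \cite{CS} and Martin \cite{Mar22}, it has been determined in all cases by Huang, Jiang and Yang \cite{HJY}. Much less is known as the dimension $n$ grows. Alzati and Pirola \cite{AP} prove that $\irr(A)\geq n+1$. Building on the study of zero-cycles by Voisin \cite{Voi} and Martin \cite{Mar20}, Colombo, Martin, Naranjo and Pirola \cite{CMNP} improve this to $(3n+1)/2$ for very general $A$ with $n\geq3$. The known upper bounds are of a different order. Moretti and Rojas \cite{MR} obtain $2^n$ for Jacobians, and the system $|2\Theta|$ gives $2^nn!$ for any principal polarization. Chen and Martin ask in their survey \cite{CM} for the rate of growth in the very general case.\\

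We show that the growth is at least exponential. This follows from a classification: below an exponential threshold, group quotients are the only maps.

\begin{theorem}\label{main}
There is an absolute constant $c>1$ such that the following holds for every $n$ and every polarization type. Let $A$ be a very general polarized complex abelian variety of dimension $n$ and of that type. Let $f:A\dashrightarrow S$ be a generically finite dominant rational map with $\deg f<c^n$. Then $f$ is birationally equivalent to $A\to A/G$, where $G$ is a finite group of automorphisms of the form $z\mapsto\pm z+z_0$.
\end{theorem}

Thus $S$ is birational to an abelian variety or to a Kummer variety. For $n\geq2$ these have Kodaira dimension $0$, and we obtain:

\begin{corollary}\label{cor}
Let $A$ be as above, with $n\geq2$. Every dominant rational map from $A$ to a uniruled variety of dimension $n$ has degree at least $c^n$. In particular,
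\[\irr(A)\geq c^n\qquad\text{and}\qquad \irr(A/\{\pm1\})\geq c^n/2.\]
\end{corollary}

For a very general principally polarized $A$, this places $\log\irr(A)$ between constant multiples of $n$ and of $n\log n$. We do not know which is the true order. We have not tried to optimize $c$. The value given by the proof is extremely close to $1$, so the bound of \cite{CMNP} remains better unless $n$ is very large.\\

We first prove the classification for a special, non-simple abelian variety, and then pass to the very general one. The special variety is obtained by gluing a large but fixed number $r+1$ of very general factors along torsion points of exponentially large order. If $f$ has small degree, the gluing forces its fibers to inject, up to translations, into \emph{each one} of the simple quotients. The ramification of $f$ can then be bounded from above in terms of a single factor. On the other hand, if $f$ is not a group quotient, we bound the ramification from below by a sum over \emph{all} the factors. The constants in both bounds are absolute, so they are incompatible for large $r$.

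The upper bound requires that the factors have no subvarieties of small degree. For principal polarizations this is not visible in cohomology, and we rely on a recent theorem of Engel and Schreieder \cite{ES}, recalled as Theorem \ref{ES} below. Other borrowed methods are credited where they appear.\\

Section \ref{sec divisors} contains the two estimates: the lower bound is in Section \ref{sec lower} and the upper bound in Section \ref{sec upper}. Section \ref{sec glued} combines them to classify maps of small degree on glued abelian varieties. In Section \ref{sec general} we construct glued varieties of every polarization type and deduce Theorem \ref{main}.

\section{Abelian varieties without small subvarieties}\label{sec divisors}

\subsection{Generalities}
We work over $\C$, and subvarieties are irreducible. Divisor classes are numerical classes with rational coefficients. We write $\alpha\succeq\alpha'$ if $\alpha-\alpha'$ is pseudoeffective. This relation is preserved by pullback under surjective morphisms and by pushforward under generically finite ones. A \emph{model} of $A$ is a birational morphism $\mu:X\to A$ with $X$ smooth and projective. We often use the same symbol for a class and its pullback.

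Let $A$ be an abelian variety of dimension $g$ with an ample class $\theta$. For a subvariety $W$ of dimension $j$ put $\deg W=\theta^j\cdot W$. We consider two conditions on $(A,\theta)$:
\begin{itemize}
\item[(S1)] $\deg W\geq\dfrac{\theta^g}{2^kk!}$ for every subvariety $W$ of codimension $k$.
\item[(S2)] $g$ is a positive multiple of $32000$, and $\deg W\geq2^{g/16}(g/6)^j$ for every subvariety $W$ of dimension $j\geq1$.
\end{itemize}

We call $A$ \emph{multiplicity-free} if it is isogenous to a product of pairwise non-isogenous abelian varieties of dimension at least $2$ with endomorphism ring $\Z$. In that case we denote by $A_0,\ldots,A_r$ its simple abelian subvarieties and by $V=V_0\oplus\cdots\oplus V_r$ the corresponding decomposition of $T_0A$. We put
\[\pi_a:A\to Q_a:=A\Big/\sum_{b\neq a}A_b,\]
and we fix an ample class $\theta_a$ on each $Q_a$. The $\theta_a$ form a basis of $\mathrm{NS}(A)_\Q$. The idempotents of $\End(A)_\Q=\Q^{r+1}$ are the projections $\epsilon_I$ onto $\bigoplus_{a\in I}V_a$, for $I\subseteq\{0,\ldots,r\}$.

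\subsection{A lower bound for adjoint classes}\label{sec lower}
The first lemma adapts the argument of Koll\'ar and of Ein and Lazarsfeld on singularities of theta divisors (cf.~\cite{EL}). We use multiplication maps to twist by fractional classes, as in \cite{JP}.

\begin{lemma}\label{klt}
If $(A,\theta)$ satisfies \emph{(S1)}, then $(A,D)$ is klt for every effective $\Q$-divisor $D\equiv\theta/6$.
\end{lemma}

\begin{proof}
Suppose that the multiplier ideal $\mathcal J(D)$ defines a non-empty subscheme $Y$, of dimension $j$ and codimension $k\geq1$. The polynomial
\[p(x)=\int_A\mathrm{ch}(\OO_Y)\exp(x\theta)\]
has degree $j$. By (S1), its leading coefficient is at least $\theta^g/(2^kk!\,j!)$.

Let $x>1/6$ and $\eta>0$ be rational. For sufficiently divisible $m$ there are line bundles $L\equiv[m]^*(x\theta)$ and $H\equiv[m]^*(\eta\theta)$, with $H$ very ample. The scheme $Y_0=[m]^{-1}Y$ is defined by $\mathcal J([m]^*D)$. By Nadel vanishing \cite[Thm.~9.4.8]{Laz}, the map $H^0(L)\to H^0(L|_{Y_0})$ is surjective and $(L\otimes H^u)|_{Y_0}$ has no higher cohomology for $u\geq0$. Since $\chi(L|_{Y_0})=m^{2g}p(x)$, we get
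\[p(x)\leq x^g\theta^g/g!.\]

Let $Y_i$ be the intersection of $Y_0$ with $i$ general members of $|H|$. By induction on $i$, the sheaf $(L\otimes H^u)|_{Y_i}$ has no higher cohomology for $u\geq i$. For $u=i$, its Euler characteristic is $m^{2g}$ times the $i$-th forward difference of $p$ at $x$ with step $\eta$. These differences are therefore non-negative. Letting $\eta\to0$, all derivatives of $p$ are non-negative for $x\geq1/6$. Taylor expansion at $1/6$ now gives
\[\binom gk\Big(x-\frac16\Big)^j\leq2^kx^g\qquad\text{for }x\geq\frac16.\]
Taking $x=g/(6k)$, and reading $0^0=1$ when $j=0$, we find
\[3^{-k}\geq\binom gk\Big(\frac kg\Big)^k\Big(\frac jg\Big)^j\geq\Big(\frac jg\Big)^j\geq\exp(-k),\]
which is false.
\end{proof}

In the next statement the coefficients $\ell_a$ may have very different sizes, and the constant does not depend on the number of factors.

\begin{proposition}\label{lower}
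Let $A$ be multiplicity-free, and assume that every $(A_a,\theta_a)$ satisfies \emph{(S1)}. Let $\mu:X\to A$ be a model and $N$ a nef class on $X$. If $\mu_*N=\sum\ell_a\theta_a$ with all $\ell_a\geq1/12$, then
\[K_X+N\succeq\frac1{12}\sum_a\theta_a.\]
\end{proposition}

\begin{proof}
We only use that the conclusion of Lemma \ref{klt} holds for each $(A_a,\theta_a)$. Being klt can be checked on an \'etale cover, so this hypothesis passes to the quotients $A/A_a$. We argue by induction on the number of factors, the case $A=0$ being trivial.

Since the pseudoeffective cone is closed, we may assume that $N$ is ample. After scaling $N$ down and renumbering, we may assume that $\ell_0=1/12$. Represent $N$ by a rational multiple of a general very ample divisor, and let $D$ be its pushforward to $A$. The support of $D$ is irreducible and ample, so it dominates $A'=A/A_0$.

By flattening, there is a model $\nu:Y\to A'$ such that the strict transform $D_Y$ of $D$ in $A_Y=A\times_{A'}Y$ contains no fiber of $q:A_Y\to Y$. The variety $A_Y$ is smooth and $K_{A_Y}=q^*K_Y$. The total transform of $D$ is $D_Y+q^*E$ with $E$ exceptional for $\nu$. Hence
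\[D_Y\equiv\frac1{12}\theta_0+q^*N',\qquad\text{where}\quad\nu_*N'=\sum_{a\geq1}\ell_a\theta_a.\]

The class $N'$ is nef. Indeed, $\sum_{a\geq1}A_a\to A'$ is an isogeny, so a finite cover of any curve in $Y$ lifts to a curve in $A_Y$ on which $\theta_0$ has degree $0$. A general translate of this lift by $A_0$ is not contained in $D_Y$. By induction, $K_Y+N'\succeq\frac1{12}\sum_{a\geq1}\theta_a$, and therefore
\[K_{A_Y}+D_Y\succeq\frac1{12}\sum_{a\geq0}\theta_a.\]

The restriction of $2D_Y$ to each fiber of $q$ has class $\theta_0/6$ and is thus klt. By the restriction theorem \cite[Thm.~9.5.1]{Laz}, the pair $(A_Y,2D_Y)$ is klt. If $F$ is an exceptional divisor over $A_Y$, with discrepancy $k_F\geq1$, then
\[2\,\mathrm{ord}_F(D_Y)<k_F+1\leq2k_F.\]
Let $X'$ be a model dominating both $X$ and $A_Y$, and let $D'$ be the strict transform of $D$ on it. The last inequality shows that $K_{X'}+D'\succeq K_{A_Y}+D_Y$. We conclude by pushing forward to $X$.
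\end{proof}

\subsection{An upper bound for ramification}\label{sec upper}
We now bound the Seshadri constant of an \emph{arbitrary} set of exponentially many points. The proof follows the growth of base loci by differentiating sections. This method goes back to \cite{EKL,Nak} and is developed in \cite{AI,Bal}.

Fix once and for all an integer $t>6\exp(6006)$.

\begin{proposition}\label{seshadri}
Let $(Q,\theta)$ have dimension $g$ and satisfy \emph{(S2)}, and put $P=2^{g/32}$. Let $\Sigma\subset Q$ be a set of at most $P$ points, and let $E$ be the exceptional divisor of the blow-up of $\Sigma$. Then $t\theta-gE$ is nef and big.
\end{proposition}

\begin{proof}
Fix a $\Q$-divisor representing $\theta$. For rational $s>0$, let $|\theta|_s$ be the set of effective $\Q$-divisors $D\sim_\Q\theta$ with multiplicity at least $s$ at each point of $\Sigma$. Let $\Bs(s)\subseteq Q$ be the intersection of their supports. This set increases with $s$. Counting conditions and using (S2) for $W=Q$, we have
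\begin{equation}\label{volume}
\vol(\theta-sE)\geq\theta^g-Ps^g>0\qquad\text{for }s\leq g/6.
\end{equation}

We first claim that for a subvariety $W$,
\begin{equation}\label{diff}
W\subseteq\Bs(s')\ \text{ and }\ D\in|\theta|_s\quad\Longrightarrow\quad\mult_WD\geq s-s'.
\end{equation}
Put $\nu=\mult_WD$, fix $k_0$ with $k_0\theta$ very ample, and write $kD=\mathrm{div}(\sigma)$ for $k$ large and divisible. The sheaf of differential operators of order at most $k\nu$ on $\OO(k\theta)$ is an iterated extension of trivial bundles. As $H^1(\OO(k_0\theta))=0$, its twist by $k_0\theta$ is globally generated. Applying a suitable global operator to $\sigma$, we obtain a section of $\OO((k+k_0)\theta)$ that does not vanish identically on $W$ and has order at least $k(s-\nu)$ along $\Sigma$. If $s-\nu>s'$, this contradicts $W\subseteq\Bs(s')$ for large $k$. This proves \eqref{diff}.

Now put
\[l=g/1000,\qquad q=1+6/l,\qquad s_i=\frac g6\,q^{\,i-g-l}\quad(1\leq i\leq g+l).\]
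Since $l\geq32$, we have $2^7\leq q^l\leq2^9$. Also $q^{g+l}\leq\exp(6006)$, so $s_1>g/t$. It suffices to prove that $\Bs(s_1)$ is finite, for then $\theta-s_1E$ is nef and the proposition follows.

Suppose not, and let $j\leq g$ be the largest index with $\dim\Bs(s_j)\geq j$. By \eqref{volume}, $j<g$. Choose a subvariety $W\subseteq\Bs(s_j)$ of dimension $j$. Put $s=s_{j+l}$, and $s_i'=\min(s_i,s)$ for $j<i\leq g$. Then $\dim\Bs(s_i')<i$.

Take $k$ so divisible that the loci $\Bs(s_i')$ and $\Bs(s)$ are cut out by the corresponding subsystems of $|k\theta|$. Resolve the base ideals of these systems by a morphism that is an isomorphism outside $\Bs(s)$. Let $M_i$ and $M$ be their free parts divided by $k$, so that $\theta\succeq M_i\succeq M$. By \eqref{volume} and Fujita approximation \cite[Thm.~11.4.11]{Laz}, we may choose $k$ with
\[M^g\geq\theta^g-2Ps^g.\]

Let $D_i\in|\theta|_{s_i'}$ be $1/k$ times a general member of the $i$-th system. As $\dim\Bs(s_i')<i$, the divisors $D_g,D_{g-1},\ldots,D_{j+1}$ meet properly, in an effective $j$-cycle of degree $\theta^g$. The part of this cycle not contained in $\Bs(s)$ has degree
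\[\theta^jM_{j+1}\cdots M_g\geq M^g,\]
because all these classes are nef. By \eqref{diff}, the remaining part contains $W$ with coefficient at least $\prod_{i>j}(s_i'-s_j)$. Hence
\[\deg W\cdot\prod_{i=j+1}^g(s_i'-s_j)\leq2Ps^g.\]
By (S2) we have $\deg W\geq P^2s^j$, so
\begin{equation}\label{product}
\prod_{i=1}^{g-j}\frac{q^{\min(i,l)}-1}{q^l}\leq\frac2P=2^{1-g/32}.
\end{equation}

All factors on the left are less than $1$. Since $q^i-1\geq6i/l$, the product of those with $i\leq l$ is at least $q^{-l^2}6^ll!/l^l\geq2^{-9l}$. Each of the others is at least $1-2^{-7}\geq2^{-1/64}$. The left side of \eqref{product} is therefore at least $2^{-9g/1000-g/64}$. This is larger than $2^{1-g/32}$, a contradiction.
\end{proof}

We turn this into a bound of Castelnuovo type.

\begin{corollary}\label{upper}
Let $(Q,\theta)$ and $P$ be as in Proposition \ref{seshadri}. Let $h:Y\to S$ be a generically finite surjective morphism of smooth projective varieties, of degree at most $P$. If $\varphi:Y\to Q$ is a morphism that is injective on a general fiber of $h$, then
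\[2t\,h_*\varphi^*\theta\succeq h_*K_{Y/S}.\]
\end{corollary}

\begin{proof}
Choose $m$ and a line bundle $L\equiv[m]^*(t\theta)$. Let $\varphi':Y'\to Q$ be the base change of $\varphi$ by $[m]$, and let $h':Y'\to S$ be the induced map. A general fiber of $h'$ maps bijectively onto $[m]^{-1}\Sigma$, where $\Sigma$ has at most $P$ points. By Proposition \ref{seshadri} and Kawamata--Viehweg vanishing on the blow-up of $[m]^{-1}\Sigma$, this set imposes independent conditions on $H^0(Q,L)$.

Thus the torsion-free sheaf $h'_*\varphi'^*L$ is generically generated by global sections, and its first Chern class is effective. The map $h'$ is finite outside a subset of codimension $2$ in $S$. By Grothendieck--Riemann--Roch, this Chern class equals
\[h'_*\big(\varphi'^*L-\tfrac12K_{Y'/S}\big)=m^{2g}\,h_*\big(t\varphi^*\theta-\tfrac12K_{Y/S}\big).\qedhere\]
\end{proof}

\section{Maps of small degree from glued abelian varieties}\label{sec glued}

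From now on $r=24t+25$. Let $\beta$ be a positive multiple of $32000$ and put $P=2^{\beta/32}$. We say that a multiplicity-free abelian variety $A$ with factors $A_0,\ldots,A_r$ is \emph{$\beta$-glued} if, for some choice of the classes $\theta_a$:
\begin{enumerate}[label=(\alph*)]
\item if $m\in\Z$ and $m\epsilon_I\in\End(A)$ with $\epsilon_I\neq0,1$, then $P$ divides $m$;
\item $(A_a,\theta_a)$ satisfies (S1) for $0\leq a\leq r$;
\item $(Q_a,\theta_a)$ has dimension $\beta$ and satisfies (S2) for $1\leq a\leq r$.
\end{enumerate}

\begin{theorem}\label{glued}
Let $A$ be $\beta$-glued, and let $f:A\dashrightarrow S$ be a generically finite dominant rational map of degree $d<P$. Let $G$ be the group of automorphisms $z\mapsto\pm z+z_0$ that leave $f$ invariant. Then $d=|G|$; that is, $f$ is birationally equivalent to $A\to A/G$.
\end{theorem}

We keep these hypotheses throughout the section. Let $T\subseteq G$ be the subgroup of translations. We may assume that $S$ is smooth and projective and that the fibers of $f$ define a morphism $S\to\mathrm{Sym}^dA$. Choose a model $\mu:X\to A$ on which $f$ is a morphism, and put
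\[\Theta_a=f_*\theta_a.\]
These classes are nef. Indeed, $\theta_a$ is a positive multiple of the class of an effective divisor $H$ on $Q_a$. For $s\in S$ the set $\mu(f^{-1}(s))$ is finite, so after a general translation of $H$ the divisor $f_*\mu^*\pi_a^*H$ avoids $s$.

\subsection{The branches of $f$}
Choose a dense open set $S^\circ\subseteq S$ such that $U=f^{-1}(S^\circ)$ is finite and \'etale over $S^\circ$ and embeds in $A$. The correspondence $U\times_{S^\circ}U$ has two \'etale projections $p_1,p_2$ to $U$. Near each point it is the graph of a local biholomorphism $\gamma$, which we call a \emph{branch}. We view $d\gamma$ as a function with values in $\mathrm{GL}(V)$.

The following lemma is the only place where condition (a) is used.

\begin{lemma}\label{trace}
Let $R\subseteq U\times_{S^\circ}U$ be a union of components which is an equivalence relation. Then either all branches of $R$ are translations, or $\sum_\gamma d\gamma(z)=0$ for all $z\in U$, where $\gamma$ runs over the branches of $R$ at $z$.
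\end{lemma}

\begin{proof}
Let $m\leq d$ be the size of the equivalence classes. The map $\sigma(z)=\sum_\gamma\gamma(z)$ is a rational map from $A$ to $A$, hence a translate of an endomorphism $u$. Differentiating gives $u=\sum_\gamma d\gamma$. Since $\sigma\circ\gamma=\sigma$, we have $u\circ d\gamma=u$ for every branch of $R$, and so $u^2=mu$. Thus $u=m\epsilon_I$ for some $I$. As $m<P$, condition (a) forces $u=0$ or $u=m$. In the second case $u\circ d\gamma=u$ gives $d\gamma=1$.
\end{proof}

\begin{lemma}\label{branches}
Let $0\leq a,b\leq r$.
\begin{itemize}
\item[1.] If two points of a general fiber of $f$ have the same image in $Q_b$, then they differ by an element of $T$.
\item[2.] If $\gamma$ is a branch and $d\pi_b\circ d\gamma$ vanishes identically on $V_a$, then $\gamma\in G$.
\end{itemize}
\end{lemma}

\begin{proof}
The branches with $\pi_b\circ\gamma=\pi_b$ form an equivalence relation. For it, $d\pi_b\circ\sum d\gamma$ is a non-zero multiple of $d\pi_b$. By Lemma \ref{trace}, these branches are translations. On any other component, the equation $\pi_bp_1=\pi_bp_2$ defines a proper closed subset, which does not dominate $S$. This proves 1.

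For 2, let $Z$ be the component containing the graph of $\gamma$. By analytic continuation, the hypothesis holds for all branches of $Z$. Let $F$ be a general coset of $A_a$ and let $Z_1$ be a component of $Z\cap p_1^{-1}(F)$. Then $\pi_bp_2$ is constant on $Z_1$. By 1, the map $p_2|_{Z_1}$ descends to a rational map $F\dashrightarrow A/T$, which is necessarily affine. The space $\Hom(A_a,A)_\Q$ is spanned by the inclusion, so along $Z_1$ the differential of the branches acts on $V_a$ by a rational scalar. As $Z$ is connected, this scalar is the same on all of $Z$.

Let $R$ be the union of all components whose branches act on $V_a$ by a constant rational scalar. It is an equivalence relation. The scalars that occur form a finite subgroup of $\Q^*$, so they lie in $\{\pm1\}$. The branches with scalar $1$ form an equivalence relation with $\sum d\gamma\neq0$, so they are exactly the elements of $T$. If our branch $\gamma$ has scalar $-1$, the branches of $R$ at a point of its domain are therefore $\tau$ and $\tau\circ\gamma$, for $\tau\in T$. Lemma \ref{trace} applied to $R$ gives $|T|(1+d\gamma)=0$. In both cases $\gamma\in G$.
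\end{proof}

\subsection{The class of the correspondence}
By Lemma \ref{branches}, a branch outside $G$ makes every factor of the target depend on every factor of the source. We now measure this dependence.

\begin{proposition}\label{class}
Assume that $d\neq|G|$, and let $1\leq b\leq r$. Then $\mu_*f^*\Theta_b=\sum_{a=0}^r\ell_a\theta_a$ with all $\ell_a\geq d/24$.
\end{proposition}

\begin{proof}
Let $Z$ run over the components of $U\times_{S^\circ}U$, and let $\overline Z$ be the closure of $Z$ in $A\times A$. Let $H$ be a general translate of an effective $\Q$-divisor of class $\theta_b$ on $Q_b$. Then
\begin{equation}\label{pushpull}
\mu_*f^*f_*\mu^*\pi_b^*H\ \geq\ \sum_Zp_{1*}\big(p_2^*\pi_b^*H\cdot\overline Z\big).
\end{equation}
Indeed, the two sides agree on $U$, the left side is effective, and by the generality of $H$ every component of the right side meets $U$.

Fix $a$, put $g=\dim A_a$, and let $F$ be a general coset of $A_a$. Degrees in $F$ are taken with respect to $\theta_a$. Suppose that $Z$ is not the graph of an element of $G$. Let $Z_1$ be a component of $\overline Z\cap p_1^{-1}(F)$. It meets $Z$ and is generically finite over $F$, of some degree $m<P$. Put
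\[x_i=(p_1^*\theta_a)^{g-i}\cdot(p_2^*\theta_b)^i\cdot Z_1,\qquad\text{so that}\quad x_0=m\deg F.\]

By Lemma \ref{branches}, the variety $W=\pi_bp_2(Z_1)$ has dimension $j$ with $1\leq j\leq\beta$. A general fiber of $Z_1\to W$ maps generically finitely onto a subset of codimension $j$ in $F$. Conditions (c) and (b) therefore give
\[x_j\geq P^2\Big(\frac\beta6\Big)^j\cdot\frac{\deg F}{2^jj!}\geq12^{-j}x_0.\]
The sequence $(x_i)$ is log-concave by the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz}, so $x_j/x_0\leq(x_1/x_0)^j$. It follows that $x_1\geq m\deg F/12$.

Now $|G|$ is a proper divisor of $d$. Hence the degrees $m$, summed over all such $Z$ and $Z_1$, add up to $d-|G|\geq d/2$. Intersecting \eqref{pushpull} with $\theta_a^{g-1}\cdot F$, we obtain $\ell_a\deg F\geq d\deg F/24$.
\end{proof}

\subsection{Comparison of the two bounds}

\begin{proof}[Proof of Theorem \ref{glued}]
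Let $1\leq b\leq r$ and put $T_b=T\cap\ker\pi_b$. Choose a model $Y$ of $A/T_b$ on which $f$ induces a morphism $h:Y\to S$. By Lemma \ref{branches}, the map $Y\to Q_b$ is injective on a general fiber of $h$, so Corollary \ref{upper} applies to it.

The classes $f_*K_{X/S}$ and $\Theta_b$ do not depend on the model $X$. We may compute them on $Y\times_{A/T_b}A$, which is \'etale over $Y$. They equal $|T_b|\,h_*K_{Y/S}$ and $|T_b|\,h_*\theta_b$ respectively. Hence
\begin{equation}\label{U}
2t\,\Theta_b\succeq f_*K_{X/S}.
\end{equation}

Assume that $d\neq|G|$. By Proposition \ref{class}, the nef class $N=\frac2df^*\Theta_b$ satisfies the hypothesis of Proposition \ref{lower}. Push the conclusion forward to $S$, and put $\Theta=\sum_{a=0}^r\Theta_a$. We get
\begin{equation}\label{L}
dK_S+f_*K_{X/S}+2\Theta_b\succeq\frac1{12}\Theta.
\end{equation}
Combining \eqref{U} with \eqref{L} and averaging over $b=1,\ldots,r$ gives
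\[dK_S\succeq\Big(\frac1{12}-\frac{2t+2}r\Big)\Theta.\]
The coefficient is positive by the choice of $r$, and $\Theta$ is big, being the pushforward of a big class. So $K_S$ is big, and hence so is $K_X$. This is impossible, since $X$ is birational to an abelian variety.
\end{proof}

\section{Very general abelian varieties}\label{sec general}

\subsection{Degrees of subvarieties}
We use the following result, which is \cite[Thm.~1.1]{ES}.

\begin{theorem}[Engel--Schreieder]\label{ES}
Let $(B,\Theta)$ be a very general principally polarized abelian variety of dimension $g$. Let $W\subset B$ be a subvariety of codimension $1\leq k<g$, and write $[W]=m\,\Theta^k/k!$. Then $m$ is divisible by every prime $p\leq(k+1)/2$.
\end{theorem}

For other polarizations we combine it with the integrality of Hodge classes, which is used in a similar way in \cite{Jiang}. Let $B$ be isogenous to a very general polarized abelian variety of dimension $g$. Let $L$ be a polarization of $B$ of type $(\delta_1,\ldots,\delta_g)$, where $\delta_i\mid\delta_{i+1}$, and put $\chi=\delta_1\cdots\delta_g$.

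By Mattuck's theorem \cite[Thm.~17.4.1]{BL}, the Hodge classes of $B$ in degree $2k$ are the rational multiples of $L^k$. In a symplectic basis one sees that $L^k/(k!\,\delta_1\cdots\delta_k)$ is a primitive integral class. So the class of a subvariety $W$ of dimension $j$ and codimension $k$ is a positive integer $m_W$ times this class. For any ample class $\theta$, with $v=\theta^g/g!$, we get
\begin{equation}\label{weight}
\deg W=w(W)\,v^{j/g}\,\frac{g!}{k!},\qquad\text{where}\quad w(W)=m_W\frac{\delta_{k+1}\cdots\delta_g}{\chi^{j/g}}\geq1.
\end{equation}
In particular, $(B,\theta)$ satisfies (S1) whenever $v\leq2^g$.

Call a type \emph{good} if, for every prime $p$, either all the valuations $v_p(\delta_i)$ are equal, or $v_p(\delta_g)>v_p(\delta_{g-1})$. The principal type is good.

\begin{lemma}\label{good}
Let $g$ be larger than an absolute constant. Let $B$ be very general of dimension $g$ and of a good type, and let $\theta$ be an ample class with $\theta^g\geq g!$. Then $\deg W\geq2^{g/8}(g/6)^j$ for every subvariety $W$ of dimension $j\geq1$.
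\end{lemma}

\begin{proof}
We have $g!/k!\geq(g!)^{j/g}\geq(g/3)^j$. If $j\geq g/2$, the lemma follows at once from \eqref{weight}.

Let $j<g/2$. Write $w(W)=\prod_pp^{w_p}$, where
\[w_p=v_p(m_W)+\sum_{i>k}v_p(\delta_i)-\frac jg\sum_{i=1}^gv_p(\delta_i).\]
The valuations $v_p(\delta_i)$ are non-decreasing in $i$, so $w_p\geq0$. If $v_p(\delta_g)>v_p(\delta_{g-1})$, they stay non-decreasing when the last one is lowered by $1$. In that case $w_p\geq1-j/g\geq1/2$.

Suppose instead that they are all equal, and that $p\leq g/4$. Dividing $L$ by $\delta_1$ does not change $m_W$, so we may assume that $p\nmid\chi$. There is an isogeny $\phi$ of degree $\chi$ from $B$ to a very general principally polarized abelian variety, with $L=\phi^*\Theta$. Then
\[\phi_*[W]=m_W\,\delta_{k+1}\cdots\delta_g\,\Theta^k/k!,\]
and Theorem \ref{ES} gives $p\mid m_W$.

Thus $w(W)\geq\prod_{p\leq g/4}p^{1/2}$. By the prime number theorem, this is at least $2^{g/8}$ for large $g$.
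\end{proof}

\subsection{Construction of glued abelian varieties}
We pass from a product to a neighboring lattice, in the manner of Kneser.

\begin{proposition}\label{exist}
Let $\beta$ be a multiple of $32000$ larger than an absolute constant, and let $n\geq2r\beta$. For every type $\delta=(\delta_1,\ldots,\delta_n)$ there is a $\beta$-glued abelian variety with a polarization of type $\delta$.
\end{proposition}

\begin{proof}
We first write $\delta$ as the type of a product $B_0\times\cdots\times B_r$ in which $B_1,\ldots,B_r$ have dimension $\beta$ and good type. This amounts to distributing the $n$ numbers $v_p(\delta_i)$ among the factors, separately for each prime $p$. If some value occurs at least $r\beta$ times, we give $\beta$ copies of it to each of $B_1,\ldots,B_r$. Otherwise, since $n\geq2r\beta$, the $r$ largest numbers are strictly larger than the $r(\beta-1)$ smallest. We then give each of $B_1,\ldots,B_r$ one of the former and $\beta-1$ of the latter. The remaining numbers go to $B_0$.

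Choose the $B_a=V_a/\Lambda_a$ very general of these types. They are pairwise non-isogenous, have endomorphism ring $\Z$, and have dimensions $g_a\geq\beta$. Choose ample classes $\theta_a$ on them with $1\leq\theta_a^{g_a}/g_a!\leq2$. We also regard $\theta_a$ as a class on the quotient of $V_a$ by any lattice commensurable with $\Lambda_a$.

Let $\omega$ be the alternating form of the product polarization on $\Lambda=\bigoplus\Lambda_a\subset V$. Choose primitive vectors $y_a\in\Lambda_a$ and put $y=\sum y_a$. Let $\lambda:\Lambda\to\Z$ be a surjective linear form proportional to $\omega(y,\cdot)$; thus $\lambda(y)=0$. With $P=2^{\beta/32}$, the transvection
\[\tau(x)=x+\lambda(x)\,y/P\]
preserves $\omega$. Put $\Lambda'=\tau(\Lambda)$ and $A=V/\Lambda'$, keeping the complex structure of $V$. Then $\omega$ is a polarization of type $\delta$ on $A$, and $A$ is isogenous to $\prod B_a$. We check the three conditions.

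(a) Suppose that $m\epsilon_I$ preserves $\Lambda'$, with $\epsilon_I\neq0,1$. Apply it to $\tau(x)$, where $\lambda(x)=1$. Since $\Lambda'\subseteq\Lambda+\Z y/P$, we get
\[m\sum_{a\in I}y_a\equiv m'y\pmod{P\Lambda}\]
for some integer $m'$. A component outside $I$ shows that $P\mid m'$. A component in $I$ then shows that $P\mid m$.

(b) The lattice $\Lambda_a^-=\{x\in\Lambda_a:P\mid\lambda(x)\}$ has index at most $P$ in $\Lambda_a$. It lies in $\Lambda'$, because $x=\tau(x-\lambda(x)y/P)$. So on $A_a=V_a/(\Lambda'\cap V_a)$ we have $\theta_a^{g_a}/g_a!\leq2P\leq2^{g_a}$, and (S1) follows from \eqref{weight}.

(c) Let $a\geq1$. The lattice of $Q_a$ lies between $\Lambda_a^-$ and $\Lambda_a+\Z y_a/P$. Hence $V_a/\Lambda_a^-$ covers $Q_a$ with degree at most $P^2$, and it also covers $B_a$. Let $W\subseteq Q_a$ have dimension $j\geq1$. Pull it back to $V_a/\Lambda_a^-$ and push it forward to $B_a$. Lemma \ref{good} gives $P^2\deg W\geq P^4(\beta/6)^j$, which is (S2).
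\end{proof}

\subsection{Reduction to the glued case}
Specialization through ruled components was applied to degrees of irrationality by Chen and Stapleton \cite{CS}. We combine it with the trace of $2$-forms, which lets us recover the whole map.

We use Abhyankar's theorem, cf.~\cite[\S VI.1]{Kol}: if a divisorial valuation has center of codimension at least $2$ on a regular excellent scheme, then its residue field is ruled over the residue field of the center.

\begin{proposition}\label{specialize}
Assume that there is a $\beta$-glued abelian variety $B$ of dimension $n$ with a polarization of type $\delta$. Then the conclusion of Theorem \ref{glued} holds for a very general $A$ of type $\delta$ and every $f:A\dashrightarrow S$ of degree $d<2^{\beta/32}$.
\end{proposition}

\begin{proof}
Let $k_0\subset\C$ be a countable algebraically closed field of definition of $B$ and its polarization. Let $\mathcal M$ be an irreducible fine moduli space over $k_0$ of polarized abelian varieties of type $\delta$ with level structure. We may assume that the moduli point of $A$ is generic over $k_0$. Then $A$, $S$ and $f$ are defined over a finitely generated extension $F\subset\C$ of $k_0(\mathcal M)$.

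Take a smooth variety with function field $F$ that is proper over $\mathcal M$, and blow up a closed point above $[B]$. The exceptional divisor gives a discrete valuation ring $R$ with fraction field $F$, uniformizer $\varpi$ and residue field $k$. Embed $k$ in $\C$ over $k_0$. We have an abelian scheme $\mathcal A$ over $R$ with generic fiber $A_F$ and special fiber $B_k$.

Put $L=F(A)$ and $K=F(S)$. Let $v$ be the valuation of $L$ defined by the special fiber, and let $w$ be its restriction to $K$. The residue fields satisfy $k\subseteq\overline K\subseteq\overline L=k(B)$ and $[\overline L:\overline K]\leq d$. After extending scalars to $\C$, Theorem \ref{glued} shows that $\overline K$ is the function field of a quotient of $B$ by automorphisms $z\mapsto\pm z+z_0$. Consequently $\overline K$ is not uniruled, and every regular $2$-form on $B_k$ comes from $\Omega^2_{\overline K/k}$.

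We claim that $v$ is the only extension of $w$ to $L$. The residue field of another extension $v'$ would be finite over $\overline K$, hence of transcendence degree $n$ over $k$. So $v'$ would be divisorial. Its center on $\mathcal A$ would lie in the special fiber without being the generic point of that fiber. By Abhyankar's theorem its residue field would be ruled, which would make $\overline K$ uniruled. This proves the claim.

Since $\varpi$ is a uniformizer for both $v$ and $w$, the ring $\OO_v$ is therefore finite and \'etale of degree $d$ over $\OO_w$. The normalized trace $\Pi=\frac1d\mathrm{Tr}\otimes1$ is an idempotent operator on
\[\Omega^2_{\OO_v/R}=\OO_v\otimes_{\OO_w}\Omega^2_{\OO_w/R},\]
and it reduces modulo $\varpi$ to the normalized trace of $\overline L/\overline K$.

Let $H=H^0(\mathcal A,\Omega^2_{\mathcal A/R})$, so that $\Omega^2_{\OO_v/R}=\OO_v\otimes_RH$. The trace of a regular form is regular on any smooth projective model of $S$. So $\Pi$ preserves $H\otimes_RF$, and hence it preserves $H$. On $H/\varpi H$ it is the identity. The idempotent $1-\Pi$ thus maps $H$ into $\varpi H$, and so it vanishes on $H$.

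We have shown that every regular $2$-form on $A$ is pulled back from $S$. Hence $\bigwedge^2d\gamma=1$ for every branch $\gamma$ of $f$. As $n\geq3$, a linear map that preserves all $2$-planes is a scalar, so $d\gamma=\pm1$. Every branch therefore extends to an automorphism $z\mapsto\pm z+z_0$ that leaves $f$ invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\beta$ be the largest multiple of $32000$ with $2r\beta\leq n$. There is an absolute constant $n_0$ such that, for $n\geq n_0$, we have $\beta\geq n/(4r)$ and Proposition \ref{exist} applies. By Proposition \ref{specialize}, the conclusion then holds whenever $\deg f<2^{n/(128r)}$. Put
\[c=2^{1/\max(128r,\,n_0)}.\]
For $n<n_0$, a map of degree less than $c^n$ is birational, and there is nothing to prove.
\end{proof}

\end{document}
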